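\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\parskip=\smallskipamount

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}

\begin{document}
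\title[Finiteness of the $u$-invariant]
{Finiteness of the $u$-invariant for fields of power series and of meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the field $\C((x_1,\ldots,x_n))$, or the field of meromorphic
functions on an irreducible Stein space of dimension $n$. We show that any $r$
quadratic forms over $K$ in more than $Cr$ variables have a common nontrivial
zero, where $C$ depends only on $n$. In particular, $K$ and all its finitely
generated extensions have finite $u$-invariant. The proof turns the equations
into a lifting problem for a submersion. In the Stein case this problem is
solved by an Oka principle for liftings, which is proved here.
\end{abstract}
\maketitle

\section{The $u$-invariant of analytic function fields}
\label{sec:intro}

This paper concerns systems of homogeneous quadratic equations whose
coefficients are power series, or holomorphic functions on a Stein space. We
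prove that such a system has a nontrivial solution once the number of unknowns
exceeds a constant multiple of the number of equations. The constant depends
only on the dimension of the base (Theorem \ref{main}).

We treat the question as a lifting problem. A system of equations is a map $f$
from the base $X$ to a space of quadratic maps $Q$. A solution at which the
equations have maximal rank is a lifting of $f$ to the space $E$ of pairs
$(Q,y)$ with $Q(y)=0$ and $dQ_y$ surjective.
\[
\xymatrix{ & E \ar[d]^{\pi} \\ X \ar[r]^{f} \ar[ur]^{y} & B }
\]
We first modify the system so that, locally, $f$ takes values in an open set
$B$ over which $\pi$ is a surjective submersion. We then construct a lifting.
(The precise statements are Theorems \ref{models} and \ref{lifting}.)

Here is the background. The {\em $u$-invariant} $u(K)$ of a nonreal field $K$
is the supremum of the dimensions of anisotropic quadratic forms over $K$. By
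the theorem of Tsen and Lang \cite{Lang}, the function field of an
$n$-dimensional complex algebraic variety is a $C_n$ field: forms of degrees
$d_1,\ldots,d_r$ in more than $\sum d_i^n$ variables have a common nontrivial
zero. Its $u$-invariant is therefore at most $2^n$. The proof counts
coefficients of polynomials, and it does not apply to power series in several
variables. Whether the fraction field $\C((x_1,\ldots,x_n))$ of
$\C[[x_1,\ldots,x_n]]$ is $C_n$ is an old question, still unanswered for
$n=2$.

For a single quadratic form the expected value of the $u$-invariant is $2^n$.
For $n=2$ this is due to Choi, Dai, Lam and Reznick \cite{CDLR}; see
\cite{CTOP} for finite extensions. For $n=3$ it is due to Hu \cite{Hu}. As far
as we know, the finiteness of $u(\C((x_1,\ldots,x_n)))$ has been open for every
$n\ge 4$.

For the field $\cM(X)$ of meromorphic functions on a Stein space, Benoist
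\cite{BenSurf} treated the case $\dim X=2$, where he determined the
cohomological dimension, solved the period-index problem, and applied this to
the $u$-invariant. In higher dimensions he obtained comparison theorems in
\'etale cohomology \cite{BenComp,BenAlg}. Cohomological bounds alone do not
control the $u$-invariant, since there are fields of cohomological dimension
two with infinite $u$-invariant \cite{Merk2}. We know of no earlier bound for
$u(\cM(X))$ when $\dim X\ge 3$, even for $X=\C^3$.

\begin{theorem}
\label{main}
Let the field $K$ and the constant $C$ be as in one of the following cases.
\begin{itemize}
\item[(a)] $K$ is the fraction field of a henselian regular local ring of
dimension $n$ whose residue field is algebraically closed of characteristic
zero, and $C=2^{3+n(n+7)/2}$.
\item[(b)] $K=\cM(X)$ for an irreducible reduced Stein space $X$ of dimension
$n$, and $C=8(8n+5)^2\,4^{n(n+2)}$.
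\end{itemize}
Then any $r\ge1$ quadratic forms over $K$ in more than $Cr$ variables have a
common nontrivial zero over $K$.
\end{theorem}

Case (a) includes the rings of formal and of convergent complex power series.
In case (b) there is no compactness assumption and no growth condition on the
coefficients.

\begin{corollary}
\label{cor}
Let $K$ and $C$ be as above, and let $L$ be a finitely generated extension of
$K$ of transcendence degree $e$. Then the following hold.
\begin{itemize}
\item[(i)] $u(L)\le 2^eC$.
\item[(ii)] Every central simple $L$-algebra of exponent two is Brauer
equivalent to a product of at most $2^{e-1}C$ quaternion algebras.
\end{itemize}
\end{corollary}

\begin{proof}
We use the classical reductions of \cite{Lang}. The conclusion of Theorem
\ref{main} passes to a finite extension with the same $C$, because expanding in
a basis multiplies the numbers of variables and of equations by the same
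factor. It passes from $K$ to $K(t)$ with $C$ replaced by $2C$. Indeed, take
$r$ forms in $N>2Cr$ variables whose coefficients are polynomials in $t$ of
degree at most $d$. A polynomial solution of degree at most $s$ is a zero of
$r(2s+d+1)$ forms in $N(s+1)$ variables over $K$, and it exists for large $s$.
This proves (i).

By Merkurjev's theorem \cite{Merk1}, a Brauer class of exponent two is the
Clifford invariant of an even-dimensional form with trivial discriminant. The
form may be taken anisotropic. The Clifford invariant of such a form of
dimension $2d$ is a sum of fewer than $d$ quaternion classes, so (ii) follows.
\end{proof}

The plan of the analytic part comes from Forstneri\v c's Oka principle for
liftings \cite[Theorems 4.2 and 4.7]{F}. One chooses local holomorphic liftings,
joins them over the overlaps by homotopies of holomorphic liftings, and
collapses the resulting complex to one lifting. In \cite{F} the collapse relies
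on fiber-sprays. We do not know whether our submersion has dominating sprays.
We choose the homotopies to be lines in the fibers, and we move along these
lines by exponential functions (Proposition \ref{gluing}). This step resembles
the smoothing of chains of free rational curves \cite{KMM} and the use of peak
sections in \cite{Don}. Other recent ways of deriving Oka properties from local
conditions appear in \cite{ADGWX}; we do not use them.

The algebraic part also has precursors. Over a discrete valuation ring,
improving a lattice until its reduction is stable is the minimization procedure
used by Heath-Brown \cite{HB}, and it is akin to Langton's algorithm
\cite{Langton}. Heath-Brown finds a nonsingular zero of the reduction by Gauss
sums, as we do in Proposition \ref{rich}. Leep \cite{Leep} deduced from his
theorem the $u$-invariants of $p$-adic function fields. The main new algebraic
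point here is that minimization terminates over local rings of any dimension
(Proposition \ref{bounded}).

\begin{remark}
Our constants are of size $2^{O(n^2)}$, whereas the known lower bound for
$u(K)$ is $2^n$. We do not determine the exact value, and we prove nothing
about forms of degree greater than two.
\qed\end{remark}

\section{Stable systems of quadratic forms}
\label{sec:stable}

Except in one counting argument, all rings are commutative $\Q$-algebras.
The letter $\mu$ denotes a positive rational number.

\begin{definition}
A {\em system} $(V,T)$ over a ring $R$ consists of finitely generated
$R$-modules $V,T$ and a symmetric bilinear map $b\colon V\times V\to T$. We
write $Q(y)=b(y,y)$. For a submodule $H\subset V$, we denote by $b(H)$ the
submodule of $T$ generated by $b(H,H)$. A {\em regular zero} is an element
$y\in V$ with $Q(y)=0$ and $b(y,V)=T$.

A system over a field $k$ is {\em weakly $\mu$-stable} if
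\begin{equation}
\label{stab}
   \mu\,\codim_T b(H)\le \codim_V H \quad\text{for every subspace } H\subset V.
\end{equation}
It is {\em $\mu$-stable} if this holds after extending scalars to $\bar k$. A
system over $R$ is $\mu$-stable at a prime $\gp$ if its fiber over the residue
field of $\gp$ is $\mu$-stable. The same terms apply to coherent analytic
sheaves and to points.
\end{definition}

Taking $H=V$ shows that a stable system over a field has $b(V)=T$. Stability is
unaffected if $V$ is replaced by a space mapping onto it.

A {\em presentation} of a system consists of a surjection $R^a\to V$, an
identification of $T$ with the cokernel of a matrix $A\colon R^c\to R^r$, and a
symmetric lift $\wt b\colon R^a\times R^a\to R^r$ of $b$. Over a field,
$\codim b(H)$ is upper semicontinuous in $(A,\wt b,H)$, and Grassmannians are
proper. This gives the following fact.

\begin{itemize}
\item[($*$)] The system fails to be $\mu$-stable at $\gp$ if and only if
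certain universal polynomials in the entries of $A$ and $\wt b$ lie in $\gp$.
\end{itemize}

In particular, the unstable locus is closed, and stability does not change
under field extensions.

The next lemma is an instance of Kempf's convexity argument \cite{Kempf}.
Derksen \cite{Derksen} used that argument in a similar way for tensors.

\begin{lemma}
\label{descent}
A weakly $\mu$-stable system over a field $k$ is $(\mu/2)$-stable.
\end{lemma}

\begin{proof}
We work over $\bar k$. A {\em weighting} of $V$ is a filtration
$V_s=\operatorname{span}\{e_i:\lambda_i\le s\}$, $s\ge0$, where $(e_i)$ is a
basis and $\lambda_i\ge0$. Let $(T_s)$ be a weighting of $T$, with basis
$(f_l)$ and weights $\tau_l$. Call the pair {\em admissible} if
$b(V_s,V_t)\subset T_{s+t}$ for all $s,t$. This means that
$\tau_l\le\lambda_i+\lambda_j$ whenever $f_l$ occurs in $b(e_i,e_j)$. Put
\[
  \Psi=\sum\lambda_i-\frac\mu2\sum\tau_l
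      =\int_0^\infty\bigl(\codim V_s-\mu\codim T_{2s}\bigr)\,ds
\]
and $\Psi^*=\Psi+\sum\lambda_i^2+\sum\tau_l^2$. If the pair is admissible and
all $V_s$ are defined over $k$, then $\Psi\ge0$ by (\ref{stab}), because
$T_{2s}\supset b(V_s)$.

Suppose that a subspace $H$ over $\bar k$ violates $(\mu/2)$-stability. Give
weight $0$ to $H$ and $b(H)$, and a small weight $\epsilon>0$ to complements.
This pair is admissible and has $\Psi^*<0$.

For fixed bases, the admissible weights form a closed convex cone, and only
finitely many cones occur. Hence $\Psi^*$ attains its minimum, which is
negative. Any two filtrations have a common adapted basis, so strict convexity
shows that the minimizing pair is unique. It is then Galois invariant, hence
defined over $k$. This gives $\Psi^*\ge0$, a contradiction.
\end{proof}

\begin{lemma}
\label{thick}
Let $\Lambda$ be a finite dimensional algebra over an algebraically closed
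field $k$, generated by $e$ elements. A system over $\Lambda$ which is
$\mu$-stable at every maximal ideal is $(\mu/2^{e+1})$-stable when regarded as
a system over $k$.
\end{lemma}

\begin{proof}
Write $\Lambda$ as a product of local algebras, so that $V=\bigoplus V_j$ and
$T=\bigoplus T_j$. For a $k$-subspace $H\subset V$ put
$H_j=V_j\cap(H+\bigoplus_{i>j}V_i)$, and use the same notation in $T$. Then
$\codim H=\sum\codim H_j$ and $b(H_j)\subset b(H)_j$. So we may assume that
$\Lambda$ is local, with maximal ideal $\gm=(t_1,\ldots,t_e)$.

Order the exponents $z\in\N^e$ by degree and then lexicographically. For a
finite $\Lambda$-module $M$ put $M_{>z}=\sum_{z'>z}t^{z'}M$. For a $k$-subspace
$H\subset M$ put
\[
   H_z=\{\bar u\in M/\gm M : t^zu\in H+M_{>z}\}.
\]
Then $\codim H=\sum_z\codim H_z$. For $H\subset V$ we have
$b(H_{z'},H_{z''})\subset b(H)_{z'+z''}$. Given $z$, take
$z'=\lfloor z/2\rfloor$ and $z''=\lceil z/2\rceil$, componentwise. Applying
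(\ref{stab}) to $H_{z'}\cap H_{z''}$ gives
\[
   \mu\codim b(H)_z\le \codim H_{z'}+\codim H_{z''}.
\]
Each of the maps $z\mapsto z'$ and $z\mapsto z''$ is at most $2^e$ to one.
Summing over $z$ proves the lemma.
\end{proof}

Stable systems have many regular zeros. We need this for several mutually
orthogonal zeros at once.

\begin{definition}
Consider a system over an algebraically closed field, with $\dim V=a$ and
$\dim T=r$. A tuple $(y_1,\ldots,y_g)\in V^g$ is {\em independent} if the map
$V\to T^g$, $v\mapsto(b(y_i,v))_i$, is surjective. For
$\Gamma\subset\{(i,j):1\le i\le j\le g\}$, let $\Delta_\Gamma\subset V^g$ be
the set of tuples which are not independent and satisfy $b(y_i,y_j)=0$ for all
$(i,j)\in\Gamma$. The system is {\em $(h,s)$-rich} if
\[
   \dim\Delta_\Gamma\le ga-|\Gamma|\,r-s
   \quad\text{for all } g\le h \text{ and all } \Gamma.
\]
\end{definition}

A $(1,1)$-rich system has a regular zero. Indeed, $Q^{-1}(0)$ has dimension at
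least $a-r$, and its nonregular points form a set of smaller dimension.

\begin{proposition}
\label{rich}
If $\mu\ge4h^2$, then a $\mu$-stable system over an algebraically closed field
is $(h,\mu/2-h)$-rich.
\end{proposition}

\begin{proof}
Let $\Theta_\rho$ be the set of $\alpha\in T^*$ for which $\alpha\circ b$ has
rank $\rho$. Let $\alpha$ be a smooth point of $\Theta_\rho$, and let $H$ be
the kernel of $\alpha\circ b$. Every tangent vector to $\Theta_\rho$ at
$\alpha$ annihilates $b(H)$. Hence $\dim\Theta_\rho\le\rho/\mu$. (This tangent
space argument is familiar from the study of tensor ranks; see \cite{AKZ}.)
Since $\Theta_\rho$ is a cone, $\Theta_0=\{0\}$ and $\Theta_\rho=\emptyset$ for
$0<\rho<\mu$.

Specialize the system to a finite field of odd characteristic, keeping the
dimensions of all $\Theta_\rho$ and $\Delta_\Gamma$ unchanged. We count points
over its finite extensions $\F_q$. For a tuple $\alpha$ of elements of $T^*$,
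let $|\alpha|$ be the largest rank of its entries. The number of $d$-tuples
with $|\alpha|=\rho$ is $O(q^{d\rho/\mu})$.

Every point of $\Delta_\Gamma(\F_q)$ lies in one of the linear spaces
\[
   L_\alpha=\Bigl\{y\in V^g:\sum_i\alpha_i\,b(y_i,\cdot)=0\Bigr\},
   \qquad \alpha=(\alpha_1,\ldots,\alpha_g)\ne0.
\]
The codimension $c_\alpha$ of $L_\alpha$ is at least $|\alpha|$. With a
nontrivial additive character $\chi$, the number of $y\in L_\alpha$ satisfying
the equations indexed by $\Gamma$ is
\[
   q^{-|\Gamma|r}\sum_{\beta\in(T^*)^\Gamma}\ \sum_{y\in L_\alpha}
   \chi\Bigl(\sum_{(i,j)\in\Gamma}\beta_{ij}\,b(y_i,y_j)\Bigr).
\]
The quadratic form in parentheses has rank at least $|\beta|$ on $V^g$. Its
rank on $L_\alpha$ is thus at least
$\max(0,|\beta|-2c_\alpha)\ge|\beta|/2-c_\alpha$. The inner Gauss sum therefore
has modulus at most $q^{ga-c_\alpha/2-|\beta|/4}$. Since $|\Gamma|\le h^2$ and
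$\mu\ge4h^2$, we have
\[
   \sum_\beta q^{-|\beta|/4}=O(1),\qquad
   \sum_{\alpha\ne0}q^{-|\alpha|/2}=O(q^{h-\mu/2}).
\]
Hence $\#\Delta_\Gamma(\F_q)=O(q^{ga-|\Gamma|r+h-\mu/2})$, and the Lang--Weil
estimates \cite{LW} give the bound on the dimension.
\end{proof}

\begin{lemma}
\label{perp}
Let $h,s,m\ge1$ be integers, and let $(V,T)$ be $(h+2,s+m)$-rich. Call a pair
of zeros $(y_1,y_2)$ {\em good} if it is independent and the restriction of the
system to
\[
   V'=\{v\in V: b(y_1,v)=b(y_2,v)=0\}
\]
is $(h,s)$-rich. Then the pairs of zeros which are not good form a
constructible set of dimension at most $2(a-r)-m-1$.
\end{lemma}

\begin{proof}
By richness, the pairs of zeros which are not independent form a set of
dimension at most $2(a-r)-s-m$. Suppose that $(y_1,y_2)$ is independent. A
tuple $(v_1,\ldots,v_g)$ is then independent in $V'$ if and only if
$(y_1,y_2,v_1,\ldots,v_g)$ is independent in $V$.

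Given equations $\Gamma$ for the $v_i$, let $\Gamma^+$ consist of these
together with $Q(y_1)=Q(y_2)=0$ and $b(y_1,v_i)=b(y_2,v_i)=0$ for all $i$. The
set $\Delta_\Gamma$ for $V'$ is the fiber of $\Delta_{\Gamma^+}$ over
$(y_1,y_2)$. With $d=g(a-2r)-|\Gamma|r$ we have
\[
   \dim\Delta_{\Gamma^+}\le 2(a-r)+d-s-m.
\]
Thus the fiber has dimension at most $d-s$ outside a set of pairs of dimension
at most $2(a-r)-m-1$.
\end{proof}

\section{Stable models}
\label{sec:models}

In this section we spread a stable system over a function field to one which is
stable at every point. We write $\ell$ for length. The first step is a uniform
estimate over discrete valuation rings.

\begin{lemma}
\label{dvr}
Let $S$ be a Noetherian ring and $x\in S$. Let $(V,T)$ be a system over $S$
with $V=S^a$ which is $\mu$-stable at all primes not containing $x$. There is a
constant $c$ with the following property. For every homomorphism from $S$ to a
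discrete valuation ring $O$ taking $x$ to a uniformizer, and every submodule
$V'\subset V_O$ of finite colength,
\[
   \ell\bigl(T_O/b(V')\bigr)\le\frac2\mu\,\ell(V_O/V')+c.
\]
\end{lemma}

\begin{proof}
Consider the Grassmannian over $S$ of subbundles $H\subset V$ of corank $\rho$.
Away from $x=0$, the fibers of the coherent sheaf $T/b(H)$ have dimension at
most $\lfloor\rho/\mu\rfloor$. Its Fitting ideal of index
$\lfloor\rho/\mu\rfloor$ therefore contains a power $x^d$, and we can take the
same $d$ for all $\rho$. Fitting ideals commute with base change. By the
structure of finite $O$-modules, every direct summand $H\subset V_O$ of corank
$\rho$ satisfies
\begin{equation}
\label{fitting}
   \ell\bigl(T_O/(b(H)+x^jT_O)\bigr)\le j\rho/\mu+d \qquad (j\ge0).
\end{equation}

Write $V'=\bigoplus x^{\lambda_i}Oe_i$ for a basis $(e_i)$ of $V_O$, with
$0=\lambda_0\le\lambda_1\le\cdots\le\lambda_a$. Let $H_i$ be the span of
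$e_1,\ldots,e_i$. Then $b(V')\supset x^{2\lambda_i}b(H_i)$. Filter $T_O/b(V')$
by the images of $x^{2\lambda_i}T_O$. By (\ref{fitting}), the quotient with
index $i<a$ has length at most $2(\lambda_{i+1}-\lambda_i)(a-i)/\mu+d$, and the
last term has length at most $d$. Since
$\sum_i(\lambda_{i+1}-\lambda_i)(a-i)=\ell(V_O/V')$, we may take $c=(a+1)d$.
\end{proof}

\begin{proposition}
\label{bounded}
Let $(V,T)$ be a system over $R=k[[x_1,\ldots,x_m]]$ which is $\mu$-stable at
every nonmaximal prime. If $\theta>2^{m+1}/\mu$, then the function
\[
   \Phi(V')=\ell\bigl(T/b(V')\bigr)-\theta\,\ell(V/V')
\]
is bounded above on the submodules $V'\subset V$ of finite colength.
\end{proposition}

\begin{proof}
The lengths are finite, since $b(V)=T$ at all nonmaximal primes. We may assume
that $V$ is free and that $T=b(V)$. We use induction on $m$, the case $m=0$
being trivial. Put $x=x_m$, $\bar V=V/xV$ and $\bar T=T/xT$.

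{\em Step 1: reduction to quotients with few generators over $k[[x]]$.}
The system $(\bar V,\bar T)$ over $R/xR$ is $\mu$-stable at its nonmaximal
primes. Apply the induction hypothesis with a constant strictly between
$2^m/\mu$ and $\theta/2$. We obtain an integer $w\ge1$ such that every
submodule $H\subset\bar V$ of finite colength greater than $w$ satisfies
\begin{equation}
\label{slice}
   2\,\ell\bigl(\bar T/b(H)\bigr)\le\theta\,\ell(\bar V/H).
\end{equation}

Let $H$ be the image of $V'$ in $\bar V$, and let $V''=\{v\in V:xv\in V'\}$.
Then
\[
   \ell(V/V')=\ell(\bar V/H)+\ell(V/V'').
\]
Since $x^2b(V'')\subset b(V')$, we also have
\begin{align*}
   \ell\bigl(T/b(V')\bigr)
   &\le \ell\bigl(T/(b(V')+x^2T)\bigr)+\ell\bigl(T/b(V'')\bigr)\\
   &\le 2\,\ell\bigl(\bar T/b(H)\bigr)+\ell\bigl(T/b(V'')\bigr).
\end{align*}
If $\ell(\bar V/H)>w$, then (\ref{slice}) gives $\Phi(V')\le\Phi(V'')$, and
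$V''$ has smaller colength than $V'$. Repeating this, we see that it suffices
to bound $\Phi(V')$ when $\ell(\bar V/H)\le w$. In that case $V/V'$ is
generated by at most $w$ elements over $O=k[[x]]$.

{\em Step 2: reduction to a discrete valuation ring.}
For $i<m$, the element $x_i$ acts nilpotently on $V/V'$. By the
Cayley--Hamilton theorem, $V/V'$ is annihilated by a polynomial
\begin{equation}
\label{weier}
   g_i=x_i^w+\sum_{l<w}c_{il}\,x_i^l,\qquad c_{il}\in xO.
\end{equation}
Put $\ga=(g_1^2,\ldots,g_{m-1}^2)$. Then $\ga V\subset V'$ and
$\ga T\subset b(V')$. Both lengths in $\Phi(V')$ can therefore be computed in
the system $(V/\ga V,T/\ga T)$.

The ideal $\ga$ depends on $V'$, so we consider all such ideals at once. Regard
the $c_{il}$ in (\ref{weier}) as new variables, and put
\[
   S=k[[x,(c_{il})]],\qquad
   \Lambda=S[[x_1,\ldots,x_{m-1}]]/(g_1^2,\ldots,g_{m-1}^2).
\]
The ring $\Lambda$ is an $R$-algebra. By Weierstrass division it is finite and
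free over $S$, and it is generated by $x_1,\ldots,x_{m-1}$ as an $S$-algebra.
Regard $(V\otimes_R\Lambda,T\otimes_R\Lambda)$ as a system over $S$.

Take a geometric point of $S$ at which $x\ne0$. The points of $\Lambda$ above
it lie over primes of $R$ not containing $x$, and these are nonmaximal. By
Lemma \ref{thick}, the system over $S$ is $(\mu/2^m)$-stable at this point.

Each system $(V/\ga V,T/\ga T)$ over $O$ arises from the system over $S$ by a
homomorphism $S\to O$ with $x\mapsto x$. Lemma \ref{dvr} gives
\[
   \ell\bigl(T/b(V')\bigr)\le\frac{2^{m+1}}{\mu}\,\ell(V/V')+c
\]
with $c$ independent of $V'$. Hence $\Phi(V')\le c$.
\end{proof}

\begin{corollary}
\label{improve}
Let $(V,T)$ be a system over a regular local ring of dimension at most $m$
which is $\mu$-stable at every nonmaximal prime. Then there is a submodule
$V'\subset V$ of finite colength such that $(V',b(V'))$ is
$(\mu/2^{m+3})$-stable at the maximal ideal $\gm$.
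\end{corollary}

\begin{proof}
Completion preserves the hypothesis, by ($*$), and it does not change the
submodules of finite colength. By Cohen's theorem we may thus assume that the
ring is a power series ring over a field. Take $\theta=2^{m+2}/\mu$. The
function $\Phi$ is bounded above and its values are discrete, so it has a
maximizer $V'$. Put $T'=b(V')$.

Let $H$ be a subspace of $V'/\gm V'$ and $V''\subset V'$ its preimage. The
inequality $\Phi(V'')\le\Phi(V')$ gives
\[
   \codim_{T'/\gm T'}b(H)\le\ell\bigl(T'/b(V'')\bigr)
   \le\theta\,\ell(V'/V'')=\theta\codim H.
\]
The closed fiber is therefore weakly $(1/\theta)$-stable, and Lemma
\ref{descent} applies.
\end{proof}

\begin{theorem}
\label{models}
\begin{itemize}
\item[(a)] Let $R$ be a regular local ring of dimension $n$. Let $(R^a,R^r)$ be
a system which is $\mu$-stable over the fraction field. Then there is a
submodule $V\subset R^a$ of rank $a$ such that $(V,b(V))$ is
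$(\mu/2^{n(n+7)/2})$-stable at the maximal ideal.
\item[(b)] Let $X\subset\C^m$ be an irreducible closed analytic subvariety of
dimension $n$. Let $(\cO_X^a,\cO_X^r)$ be a system which is $\mu$-stable over
$\cM(X)$. Then there is a coherent subsheaf $\cV\subset\cO_X^a$ of rank $a$
such that $(\cV,b(\cV))$ is $(\mu/2^{n(m+3)})$-stable at every point.
\end{itemize}
\end{theorem}

\begin{proof}
(a) Put $\mu_0=\mu$ and $\mu_j=\mu_{j-1}/2^{j+3}$, and begin with $V=R^a$.
Suppose that $(V,b(V))$ is $\mu_{j-1}$-stable at all primes of height less than
$j$. The unstable locus is closed, so it contains only finitely many primes
$\gp$ of height $j$. For each of them, Corollary \ref{improve} gives a
submodule $V'_\gp\subset V_\gp$ of finite colength. Replace $V$ by the set of
its elements whose images lie in all the $V'_\gp$. This changes nothing at the
other primes of height at most $j$, so the new system is $\mu_j$-stable at all
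primes of height at most $j$. After $n$ steps we are done.

(b) We regard all sheaves as sheaves on $\C^m$. The fibers outside $X$ are
zero, hence stable. We first recall how Cartan's Theorems A and B provide the
local rings needed for the argument.

Let $\cR=\cO(\C^m)$, and let $\cR_z$ be its localization at a point $z$.
Suppose that the germ at $z$ of a global section $s$ of a coherent sheaf lies
in the submodule generated by global sections $s_1,\ldots,s_l$. Then
$cs\in\sum\cR s_i$ for some $c\in\cR$ with $c(z)\ne0$. It follows that $\cR_z$
is Noetherian and has the same completion as $\cO_{\C^m,z}$, so it is regular.
By the Nullstellensatz, its primes come from the ideals $\gp_Y$ of the
irreducible subvarieties $Y$ through $z$. It also follows that, for coherent
$\cF$, the modules $H^0(\cF)\otimes\cR_z$ and $\cF_z$ have a common finite
presentation by global sections.

We write $\cF_Y$ for the localization of $H^0(\cF)$ at $\gp_Y$. This functor is
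exact, and $\cF_Y=0$ exactly when $Y$ is not contained in the support of $\cF$.
By ($*$), the points at which a system of coherent sheaves is not $\nu$-stable
form an analytic set $\Sigma$. Using a common presentation, ($*$) also shows
that the system is $\nu$-stable at $\gp_Y$ if and only if $Y\not\subset\Sigma$.

Begin with $\cV=\cO_X^a$ and $\nu=\mu$, so that $\dim\Sigma\le n-1$. Suppose in
general that $\dim\Sigma\le d<n$, and let $Z_\alpha$ be the $d$-dimensional
components of $\Sigma$. The localization of $\cR$ at $\gp_{Z_\alpha}$ is regular
of dimension at most $m$, and the system is $\nu$-stable at its nonmaximal
primes. Corollary \ref{improve} gives a submodule
$V'_\alpha\subset\cV_{Z_\alpha}$ of finite colength. It contains
$\gp_{Z_\alpha}^{j_\alpha}\cV_{Z_\alpha}$ for some $j_\alpha$.

Let $\cV_\alpha\subset\cV$ be generated by $\cI_{Z_\alpha}^{j_\alpha}\cV$ and by
finitely many global sections which generate $V'_\alpha$. It equals $\cV$
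outside $Z_\alpha$. The family $(Z_\alpha)$ is locally finite, so
$\cV'=\bigcap_\alpha\cV_\alpha$ is coherent, and $\cV'_{Z_\alpha}=V'_\alpha$.
The locus where $(\cV',b(\cV'))$ is not $(\nu/2^{m+3})$-stable is contained in
$\Sigma$ and contains no $Z_\alpha$. Its dimension is therefore less than $d$.
After $n$ steps it is empty.
\end{proof}

\section{An Oka principle for liftings}
\label{sec:lifting}

A {\em box} in $\C^m$ is a product of $2m$ compact intervals, possibly
degenerate, in the real and imaginary parts of the coordinates. A map is
holomorphic on a box if it is holomorphic in a neighborhood of it. We denote by
$\zeta$ a coordinate function multiplied by $\pm1$ or $\pm i$, and put
$\xi=\operatorname{Re}\zeta$.

Let $B$ be the Zariski open set of $\mu$-stable quadratic maps
$Q\colon\C^a\to\C^r$. Let $E$ be the set of pairs $(Q,y)$ in which $Q\in B$ and
$y$ is a regular zero of $Q$. The projection $\pi\colon E\to B$ is a
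holomorphic submersion. A holomorphic map $f$ to $B$ is a holomorphic family
$Q_x=f(x)$, and its holomorphic liftings are the holomorphic regular zeros
$y(x)$ of this family.

\begin{theorem}
\label{lifting}
Assume that $\mu\ge4(4m+1)^2$. Let $P\subset P'$ be boxes in $\C^m$, and let
$f\colon P'\to B$ be holomorphic. Then $f$ has a holomorphic lifting
$P'\to E$. Moreover, every holomorphic lifting of $f$ over $P$ is a uniform
limit on $P$ of holomorphic liftings over $P'$.
\end{theorem}

It is essential that the bound on $\mu$ does not depend on $a$ or $r$.

We shall use {\em charts} along a holomorphic regular zero $y$ on a box. The
kernels of $b_x(y(x),\cdot)$ form a holomorphic subbundle of rank $a-r$, which
is trivial and has a holomorphic complement near the box. Projecting onto it
gives affine maps $\psi_x\colon\C^a\to\C^{a-r}$, holomorphic in $x$, with
$\psi_x(y(x))=0$. By the implicit function theorem, $\psi_x$ maps the zeros of
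$Q_x$ near $y(x)$ biholomorphically onto a neighborhood of the origin. We
denote the inverse by $\phi_x$. It is defined on a ball independent of $x$.

The following proposition collapses a chain of local liftings to one lifting.
It needs no stability assumption.

\begin{proposition}
\label{gluing}
Let $Q_x$ be a holomorphic family of quadratic maps on a box $P$. Cut $P$ by
hyperplanes $\xi=\xi_j$, with $\xi_1<\cdots<\xi_l$, into consecutive boxes
$P_0,\ldots,P_l$. Let $y_i$ be a holomorphic regular zero on $P_i$. Assume that
near each face $P_{j-1}\cap P_j$ the pair $(y_{j-1},y_j)$ is independent and
$b(y_{j-1},y_j)=0$. Then $y_0$ is a uniform limit on $P_0$ of holomorphic
regular zeros on $P$.
\end{proposition}

We prove this at the end of the section, and deduce the theorem first.

\begin{proof}[Proof of Theorem \ref{lifting}]
We prove the following by induction on $j$.

\smallskip
{\bf Claim.} Let $P$ be a box of real dimension at most $j$. Let $Q_x$ be a
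holomorphic family which is $(2j+1,jm+1)$-rich for all $x$ near $P$. Then there
is a holomorphic regular zero on $P$. Moreover, every holomorphic regular zero
on a nonempty box $P_0=P\cap\{\xi\le\xi_1\}$ can be approximated on $P_0$ by
holomorphic regular zeros on $P$.
\smallskip

If $P$ is a point, there is a regular zero at this point, and it extends to a
neighborhood by the implicit function theorem. Now let $j\ge1$, and let $\xi$
be nonconstant on $P$. By induction, every slice $P\cap\{\xi=t\}$ carries a
holomorphic regular zero. In particular it suffices to prove the second
assertion. By compactness we can cut $P$ into consecutive boxes
$P_0,\ldots,P_l$ which carry holomorphic regular zeros $y_i$, where $y_0$ is
the given one. Let $\phi_i$ be a chart along $y_i$.

Near the face $P_{i-1}\cap P_i$, consider the triples $(x,t,t')$ for which the
pair $(\phi_{i-1,x}(t),\phi_{i,x}(t'))$ is not good in the sense of Lemma
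\ref{perp}, with $h=2j-1$ and $s=(j-1)m+1$. They form the preimage of a
constructible set under a holomorphic map, hence a countable union of complex
submanifolds. By the lemma, the dimension of this set is at most
\[
   m+2(a-r)-m-1<2(a-r).
\]
Its projection to the space of $(t,t')$ thus has measure zero. Replace each
$y_i(x)$ by $\phi_{i,x}(t_i)$ with a small generic constant $t_i$. We may then
assume that $(y_{i-1}(x),y_i(x))$ is good for all $x$ near the face, for every
$i$.

The common kernel of $b(y_{i-1},\cdot)$ and $b(y_i,\cdot)$ is a holomorphic
vector bundle near the face, and it is trivial there. The restricted family is
$(2j-1,(j-1)m+1)$-rich, and the face has dimension at most $j-1$. By induction
the restricted family has a holomorphic regular zero $y_i'$ on the face. Thus
$Q(y_i')=0$, $b(y_{i-1},y_i')=b(y_i,y_i')=0$, and the triple
$(y_{i-1},y_i',y_i)$ is independent.

Cut a thin slab from $P_i$ next to this face, and let it carry $y_i'$. The
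chain $y_0,y_1',y_1,\ldots,y_l',y_l$ satisfies the hypotheses of Proposition
\ref{gluing}. This proves the Claim.

By Proposition \ref{rich}, all members of $B$ are $(4m+1,2m^2+1)$-rich, so the
Claim applies with $j=2m$. One passes from $P$ to $P'$ by moving one face at a
time, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gluing}]
Let $D$ be a slightly larger open box containing $P$, and let $\delta>0$ be
small. With $\xi_0=-\infty$ and $\xi_{l+1}=+\infty$, put
\begin{align*}
   W_j&=D\cap\{\xi_j<\xi<\xi_j+4\delta\} && (1\le j\le l),\\
   D_i&=D\cap\{\xi_i+3\delta<\xi<\xi_{i+1}+\delta\} && (0\le i\le l),\\
   \Omega_i&=D\cap\{\xi_i<\xi<\xi_{i+1}+4\delta\} && (0\le i\le l).
\end{align*}
The sets $D_0,W_1,D_1,\ldots,W_l,D_l$ cover $D$, and only consecutive ones
meet. We may assume that the closures $\overline W_j$ are disjoint, that $y_i$
and a chart $(\phi_i,\psi_i)$ along it are defined near $\overline\Omega_i$,
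and that the hypothesis on $(y_{j-1},y_j)$ holds near $\overline W_j$. For
large $\kappa>0$ put
\[
   \epsilon_j=e^{\kappa(\zeta-\xi_j-2\delta)}.
\]
Then $|\epsilon_j|\le e^{-\kappa\delta}$ on $W_j\cap D_{j-1}$, and
$|\epsilon_j^{-1}|\le e^{-\kappa\delta}$ on $W_j\cap D_j$.

We look for small bounded holomorphic maps $s_i$ on $D_i$ and $s_j^\pm$ on
$W_j$, with values in $\C^{a-r}$. Writing $u_j=\phi_{j-1}(s_j^-)$ and
$v_j=\phi_j(s_j^+)$, we require
\begin{equation}
\label{match}
\begin{aligned}
   b(u_j,v_j)&=0 && \text{on } W_j,\\
   s_{j-1}-\psi_{j-1}(u_j+\epsilon_jv_j)&=0 && \text{on } W_j\cap D_{j-1},\\
   s_j-\psi_j(v_j+\epsilon_j^{-1}u_j)&=0 && \text{on } W_j\cap D_j.
\end{aligned}
\end{equation}

Suppose that we have a small solution. By the first equation, every linear
combination of $u_j$ and $v_j$ is a zero of $Q$. The other two equations then
say that $u_j+\epsilon_jv_j$ equals $\phi_{j-1}(s_{j-1})$ on $W_j\cap D_{j-1}$
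and $\epsilon_j\phi_j(s_j)$ on $W_j\cap D_j$. Hence the formulas
\[
   y=\epsilon_1\cdots\epsilon_i\,\phi_i(s_i)\ \text{ on } D_i,\qquad
   y=\epsilon_1\cdots\epsilon_{j-1}\,(u_j+\epsilon_jv_j)\ \text{ on } W_j
\]
define a holomorphic zero on $D$. It is regular on $D_i$, since $\phi_i(s_i)$
is close to $y_i$. It is regular on $W_j$, since $(u_j,v_j)$ is close to
$(y_{j-1},y_j)$ and hence independent. On $P_0\subset D_0$ it is close to
$y_0$.

It remains to solve (\ref{match}). Regard the restrictions of $\epsilon_j$ to
$W_j\cap D_{j-1}$ and of $\epsilon_j^{-1}$ to $W_j\cap D_j$ as independent
parameters in spaces of bounded holomorphic functions. They tend to zero as
$\kappa\to\infty$. The left sides of (\ref{match}) define a holomorphic map of
Banach spaces which vanishes when the unknowns and parameters are zero. Its
derivative there with respect to the unknowns has the components
\begin{equation}
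\label{linear}
   \beta_j^-s_j^-+\beta_j^+s_j^+,\qquad s_{j-1}-s_j^-,\qquad s_j-s_j^+,
\end{equation}
where $\beta_j^\pm$ are holomorphic matrices near $\overline W_j$. Both
matrices are pointwise surjective, because $(y_{j-1},y_j)$ is independent. By
Graves' theorem \cite{Graves}, it suffices to show that (\ref{linear}) is a
surjective operator. There will then be solutions for all large $\kappa$, and
they will tend to zero.

We use the classical Cousin splitting with bounds. A bounded holomorphic
function on $D\cap\{t<\xi<t'\}$ is a sum of bounded holomorphic functions on
$D\cap\{\xi<t'\}$ and on $D\cap\{\xi>t\}$, and the splitting is a bounded
linear operator. (Use a cut-off function of $\xi$ and the Cauchy transform in
$\zeta$.) This allows us to prescribe the second and third components of
(\ref{linear}).

We may therefore restrict to unknowns for which these two components vanish.
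These are given by bounded holomorphic maps $s_i$ on $\Omega_i$. We must show
that the operator
\[
   L(s_0,\ldots,s_l)=\bigl((\beta_j^-s_{j-1}+\beta_j^+s_j)|_{W_j}\bigr)_{j=1}^l
\]
is surjective. The matrices $\beta_j^\pm$ have holomorphic right inverses near
$\overline W_j$. By Runge's theorem there are polynomial matrices
$\sigma_j^\pm$ which approximate these right inverses on $\overline W_j$ and
approximate zero on all the other $\overline W_i$.

Given $g=(g_j)$, split $g_j=g_j^-+g_j^+$, with $g_j^-$ defined on
$D\cap\{\xi<\xi_j+4\delta\}$ and $g_j^+$ on $D\cap\{\xi>\xi_j\}$. Put
\[
   s_i=\sigma_i^+g_i^++\sigma_{i+1}^-g_{i+1}^-\quad\text{on }\Omega_i,
\]
omitting the undefined term for $i=0$ and for $i=l$. This is a bounded linear
operator $g\mapsto s$. The norm of the splitting does not depend on the
$\sigma_j^\pm$, so close enough approximation gives
$\|Ls-g\|\le\frac12\|g\|$. Hence $L$ is surjective.
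\end{proof}

\section{Existence of zeros}
\label{sec:proof}

We now prove Theorem \ref{main}. The modules in Theorem \ref{models} need not
be free, and the following lemma removes this difficulty.

\begin{lemma}
\label{free}
Let $(V,T)$ be a system over $R$ with a presentation $(A,\wt b)$, and let
$A_1,\ldots,A_c\in R^r$ be the columns of $A$. Choose an integer
$d\ge\max(1,\mu r)$, and let $\varphi(w)=\sum_{i=1}^dw_iw_{d+i}$ on $R^{2d}$.
Define
\[
   \wt Q\colon R^a\oplus(R^{2d})^c\to R^r,\qquad
   \wt Q(y,w^1,\ldots,w^c)=\wt b(y,y)+\sum_{l=1}^c\varphi(w^l)A_l.
\]
Then $\wt Q$ is $\mu$-stable wherever $(V,T)$ is. The projection to $V$ maps
the set of regular zeros of $\wt Q$ onto the set of regular zeros of $(V,T)$.
The same holds for coherent sheaves on a box.
\end{lemma}

\begin{proof}
In a geometric fiber, let $H$ be a subspace of codimension $\rho$. If
$\rho\ge d$, then (\ref{stab}) holds because $\mu r\le d$. If $\rho<d$, then
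$H$ meets each summand of rank $2d$ in a subspace of dimension greater than
$d$, on which $\varphi$ cannot vanish. So the span of $\wt Q(H)$ contains every
$A_l$. Also, $H$ meets the first summand in codimension at most $\rho$, and
(\ref{stab}) follows from the stability of $(V,T)$.

Reducing modulo the image of $A$ shows that regular zeros project to regular
zeros. Conversely, lift a regular zero of $(V,T)$ to $y\in R^a$, and write
$\wt b(y,y)=-\sum z_lA_l$. On a box, both steps are possible by Theorem B. Take
$w^l_1=1$ and $w^l_{d+1}=z_l$, with all other entries zero. This gives a zero
of $\wt Q$. The image of the differential there contains every $A_l$ and maps
onto $T$, so the zero is regular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The given forms define a system $(K^N,K^r)$ with $N>Cr$. Choose a subspace
$H\subset K^N$ which maximizes $\dim H-C\dim b(H)$. The maximum is positive, so
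$H\ne0$. If $b(H)=0$, we are done. Otherwise, maximality shows that $(H,b(H))$
is weakly $C$-stable, hence $(C/2)$-stable by Lemma \ref{descent}.

We choose bases of $H$ and $b(H)$ and clear denominators. It now suffices to
find a nontrivial zero of a $(C/2)$-stable system $(K^a,K^r)$, with a new
$r\ge1$, whose coefficients lie in the local ring $R$ in case (a) and in
$\cO(X)$ in case (b).

\smallskip
{\em Proof of (a).}
Theorem \ref{models} (a) gives a submodule $V\subset R^a$ of rank $a$ such that
$(V,b(V))$ is $4$-stable at the maximal ideal. Form $\wt Q$ as in Lemma
\ref{free}. By Proposition \ref{rich}, its closed fiber is $(1,1)$-rich, so it
has a regular zero over the residue field. By Hensel's lemma this lifts to a
regular zero over $R$. Its projection $y\in V$ satisfies $Q(y)=0$ and
$b(y,V)=b(V)\ne0$. Hence $y\ne0$.

\smallskip
{\em Proof of (b).}
Put $m=2n+1$. By Narasimhan's theorem \cite{Nar}, there is a proper injective
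holomorphic map $X\to\C^m$ which is an immersion on the regular locus. The image
has the same field of meromorphic functions as $X$. We may thus assume, before
clearing denominators, that $X$ is a subvariety of $\C^m$.

Theorem \ref{models} (b) gives a coherent subsheaf $\cV\subset\cO_X^a$ of rank
$a$ such that, with $\cT=b(\cV)$, the system $(\cV,\cT)$ is $\mu$-stable at
every point, where
\[
   \mu=\frac{C}{2\cdot2^{n(m+3)}}=4(4m+1)^2.
\]
Exhaust $\C^m$ by boxes $P_1\subset P_2\subset\cdots$, each contained in the
interior of the next, such that the interior of $P_1$ meets $X$. On each $P_j$
the system has a presentation. By Lemma \ref{free}, the presentation gives a
holomorphic map from $P_j$ to a space $B$ of $\mu$-stable quadratic maps.

Theorem \ref{lifting} and Lemma \ref{free} give a regular zero $y_1$ of
$(\cV,\cT)$ on $P_1$. Since $b(y_1,\cV)=\cT$ and $\cT$ has positive rank on $X$,
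there is a point $p\in X\cap P_1$ at which the $\C^a$-valued function $y_1$
does not vanish.

Suppose that a regular zero $y_j$ on $P_j$ has been constructed. Lift it by
Lemma \ref{free}, using a presentation on $P_{j+1}$. Approximate the lift by
Theorem \ref{lifting}, and project back to $\cV$. We obtain a regular zero
$y_{j+1}$ on $P_{j+1}$ with
\[
   \sup_{X\cap P_j}|y_{j+1}-y_j|<2^{-j-1}|y_1(p)|.
\]
The sequence converges locally uniformly to a holomorphic map
$y\colon X\to\C^a$. It satisfies $Q(y)=0$ and $y(p)\ne0$, so it is a nontrivial
zero over $\cM(X)$.
\end{proof}

\end{document}
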